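# Strong KPZ universality for Poisson–Kirchhoff grids and driven lattice gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove convergence to the stationary KPZ fixed point for two general classes of models, with fixed parameters and no assumption of exact solvability. The first consists of Poisson–Kirchhoff grids with arbitrary log-concave weights. The second consists of all locally irreducible finite-range lattice gases with Bernoulli invariant measures. The only further condition is that the flux has nonzero curvature, and this condition is necessary.

## 1. Results

**Poisson–Kirchhoff grids.** These are the reversible systems of Boyer, Casse, Enriquez and Singh [BCES] in which lines only cross. Fix nondegenerate log-concave laws $\pi_V,\pi_H$, both with densities or both on intervals of $\mathbb Z$. Vertical and horizontal lines enter the quadrant with independent weights of these laws. At each crossing, the incoming pair $(X,Y)$ is replaced by a sample of $\pi_V\otimes\pi_H$ conditioned to have the same sum.

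The potential $\Phi(m,n)$ lives on the faces, with $\Phi(0,0)=0$. It increases by $Y$ when we cross a horizontal line upwards, and decreases by $X$ when we cross a vertical line rightwards. The weights along any down-right path are independent, so the model extends to the plane. Its height function is $h_t(x)=\Phi(t-x,x)$.

**Lattice gases.** Let $L_0$ be a Markov generator on $\{0,1\}^{\{1,\dots,r\}}$ that conserves the number of particles, and let $L$ be the sum of its translates. We assume that the Bernoulli product measures are invariant. We also assume local irreducibility: any nearest-neighbour exchange can be produced, within a bounded window, by allowed transitions and their reversals. The height function has increments $h_t(x)-h_t(x-1)=\eta_t(x)$, and $h_t(x)$ drops by one when a particle passes from $(-\infty,x]$ to $(x,\infty)$.

In both cases start in equilibrium with $h_0(0)=0$. The increments are i.i.d., with mean $\rho$ and variance $\chi>0$. Exponential tilting gives equilibria of nearby slopes. Let $\mathsf s(\rho)$ be their growth speed, which is minus the flux, and put $\lambda=\mathsf s''(\rho)$. With $\bar h=h-\mathbb Eh$ and integer parts understood, set
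$$h^N_t(x)=(\chi N)^{-1/2}\,\bar h_{N^{3/2}t}\big(Nx-\mathsf s'(\rho)N^{3/2}t\big).$$
Let $\mathfrak h$ be the KPZ fixed point of [MQR], started from a two-sided Brownian motion of variance 2.

**Theorem 1.** *For every model above with $\lambda\neq0$, in finite-dimensional distributions in $(t,x)$,*
$$h^N_t(x)\Longrightarrow \operatorname{sgn}(\lambda)\,\mathfrak h\big(\tfrac12|\lambda|\sqrt\chi\,t,\ \tfrac12x\big).$$
*If $\lambda=0$, the limit is a Brownian motion that does not depend on $t$.*

**Corollary 2.** *Let $\sigma_V^2,\sigma_H^2$ be the variances and $c_V,c_H$ the third central moments of $\pi_V,\pi_H$. Put $\Delta=c_H\sigma_V^2-c_V\sigma_H^2$. Then, with convergence of all moments,*
$$N^{-1/3}(\Phi-\mathbb E\Phi)(\sigma_H^2N,\sigma_V^2N)\Longrightarrow(\Delta/2)^{1/3}\,\xi,$$
*where $\xi$ has the Baik–Rains law.*

The authors of [BCES] conjectured Tracy–Widom fluctuations when the two weights have opposite signs, and Gaussian fluctuations otherwise. For log-concave grids, with faces indexed by line counts, Corollary 2 gives the correct criterion for KPZ fluctuations. It is $\Delta\ne0$, and the law is the stationary counterpart of Tracy–Widom. The sign criterion fails both ways: the pair $\mathrm{Exp}(1),\mathrm{Exp}(2)$ has $\Delta\neq0$, while $-\mathrm{Unif}[0,1],\mathrm{Unif}[0,1]$ has $\Delta=0$.

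We do not treat nonstationary initial data, lines that merge or turn, or the smaller fluctuations when $\lambda=0$.

### Previous results

Convergence to the KPZ fixed point is known for solvable models, including TASEP [MQR], and ASEP and the stochastic six-vertex model [ACH]. Their Baik–Rains limits are in [BR, FS, Ag].

Quastel and Sarkar [QS] introduced an energy comparison with TASEP and stated convergence for finite-range exclusion from certain random initial data. In the form used in [DZ], their result covers a perturbative regime around TASEP. Those processes share TASEP's invariant measures and quadratic flux.

The exponent $1/3$, without a limit law, is known for some other nonsolvable models [BKS, LNS], and in a Laplace-transform sense for finite-range exclusion [QV]. General models converge to the KPZ *equation* when the asymmetry vanishes with the scale [GJ, GP].

Theorem 1 needs no small parameter and no match with a solvable model. For lattice gases it also needs no monotonicity or gradient condition.

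### Method

We add a symmetric dynamics at a large fixed rate $\kappa$, so that the system preserves the order of height functions. Order preservation gives compactness at the KPZ scale, and every limit solves Burgers' equation weakly (§§2–3).

A Hopf–Cole identity expresses the failure of a limit to be the KPZ fixed point through a nonnegative overlap (§4). The main estimate shows that if this defect is small at one scale, it is smaller at a much larger scale (§5). This identifies the limit for all large $\kappa$ (§§6–7). Analytic continuation in $\kappa$ then removes the added dynamics. Exact formulas enter only at the end, to name the limit.

The replacement argument in §3 is modelled on [GJS]. The Hopf–Cole computation follows [FQ, GP]. Pairing with an independent Brownian motion and integrating by parts appear in [DGK, GQ]. The last step of §7 is an energy comparison in the spirit of [QS].

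Constants $c,C>0$ change from line to line. A family of variables is *tame* if $\|X\|_p\le(Cp)^C$ for all $p\ge2$.

## 2. Burgers flows

In §§2 and 4–6, $h$ is a two-sided standard Brownian motion, and norms are computed with $h(0)=0$. A functional is *invariant* if $F(h+c)=F(h)$, and *equivariant* if $F(h+c)=F(h)+c$.

Let $\mathcal T_0$ be the set of equivariant nondecreasing functions of finitely many heights $h(x_i)$. These are 1-Lipschitz in the supremum norm. Let $\mathcal T$ be the $L^2$ closure of $\mathcal T_0$. It is convex, and is closed under nondecreasing equivariant functions of finitely many of its elements. The vector space
$$\mathcal B=\{c(v-v'):c\ge0,\ v,v'\in\mathcal T\}$$
contains all Lipschitz functions of finitely many increments, so it is dense in $L^2$.

The *influence* of $v\in\mathcal T_0$ is the random probability measure $\Gamma_v=\sum_i\partial_iv\,\delta_{x_i}$. The Malliavin derivative of $v$ is $y\mapsto\Gamma_v(y,\infty)-1_{y<0}$. By weak compactness of bounded monotone functions, this formula defines $\Gamma_v$ for every $v\in\mathcal T$. No mass escapes to infinity, since the mean of the derivative is the first chaos kernel of $v$ and lies in $L^2(\mathbb R)$.

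Extend $\Gamma$ by linearity and the product rule. For $v\in\mathcal T$, $g\in\mathcal B$ and $a'\in C_c^\infty$,
$$v(h+a)-v(h)=\int_0^1\!\!\int a\,d\Gamma_v(h+sa)\,ds,\qquad \mathbb E\Big[g\int a'\,dh\Big]=\mathbb E\int a\,d\Gamma_g. \tag{1}$$

For invariant $G$ and $\varphi\in C_c^\infty$ define
$$\mathcal N(G,\varphi)=\mathbb E\int\Big(\int_{-\infty}^x\varphi\,dh\Big)\Gamma_G(dx)=\lim_{\delta\to0}\mathbb E\Big[G\int\varphi\;\partial_\delta^+h\;\partial_\delta^-h\Big], \tag{2}$$
where $\partial_\delta^\pm$ are the one-sided difference quotients. The second equality follows by Gaussian integration by parts in $\partial_\delta^+h$. The limit is uniform when $G$ and the total variation of $\Gamma_G$ are bounded in $L^2$.

A *test functional* is $u=U(\langle h,\varphi_1\rangle,\dots,\langle h,\varphi_k\rangle)$. Here $\varphi_i\in C_c^\infty$ have integral one, and $U$ is equivariant with bounded derivatives of orders one to three. Put $u'=\sum U_i\varphi_i$ and
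$$\mathcal A(g,u)=\tfrac12\sum_i\mathcal N(gU_i,\varphi_i),\qquad \mathcal E(g,u)=\tfrac12\,\mathbb E\int u'\,d\Gamma_g .$$

**Definition.** A *flow of viscosity $\nu_0\in[0,1]$* is a Markov process $(h_t)_{t\in\mathbb R}$, taken modulo one global additive constant, with the following properties. It is stationary in space and time, and each $h_t-h_t(0)$ is a standard Brownian motion. Its forward and backward semigroups $P_t,P_t^*$ satisfy:

- **(F1)** Both map $\mathcal T$ into $\mathcal T$.
- **(F2)** $h_t-h_0$ has mean zero, and $\big\|b^{-1}\int_0^b(h_t-h_0)\big\|_p^2\le(Cp)^C\,t\,(b^{-1/2}+\nu_0b^{-1})$ for $b,t>0$ and $p\ge2$.
- **(F3)** For $g\in\mathcal B$ and test functionals $u$,
$$\mathbb E[g(P_tu-u)]=\int_0^t(\mathcal A-\nu_0\mathcal E)(P_s^*g,u)\,ds .$$
The same holds with $P,P^*$ exchanged and $\mathcal A$ replaced by $-\mathcal A$.

We write $g_t=P_t^*g$. All estimates for flows depend only on the constant in (F2). Optimising over $b$ gives
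$$\|h_t(x)-h_0(x)\|_p\le(Cp)^C\big(t^{1/3}+(\nu_0t)^{1/4}\big). \tag{3}$$
A flow is *inviscid* if $\nu_0=0$. In that case $\ell^{-1/2}h_{\ell^{3/2}t}(\ell x)$ is again an inviscid flow, denoted $P^{(\ell)}$.

**Lemma 3 (locality).** *If $v\in\mathcal T$ and $\Gamma_v[-R,R]=0$ almost surely, then $\mathbb E\,\Gamma_{v_t}[-1,1]\le Ce^{-cR^{3/4}}$ for $t\le1$. The same holds for $P_tv$.*

*Proof.* Let $b=R^{1/4}$. Take a smooth cutoff $\zeta$ equal to one on $[-jb,jb]$ and zero outside $[-(j+1)b,(j+1)b]$. Take a smooth probability density $k$ on $[(j+1)b,(j+2)b]$. Both vary on scale $b$. Put $M(x)=\int_{-\infty}^x\zeta''dh$ and $K(x)=\int_{-\infty}^xk$.

Since $k$ and $\zeta''$ have disjoint supports, integration by parts gives
$$\mathbb E\Big[M(\infty)\int K\,d\Gamma_g\Big]=\mathbb E\Big[gM(\infty)\int k\,dh\Big]=\mathbb E\Big[\int k\,dh\int\zeta'\,d\Gamma_g\Big].$$
Apply (F3) to $\int\zeta'dh$, which is a difference of test functionals. We obtain $\frac d{dt}\mathbb E\int\zeta\,d\Gamma_{g_t}=\mathbb E\int\Xi\,d\Gamma_{g_t}$, where
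$$2\Xi=-M+M(\infty)K-\zeta'\!\int k\,dh+\nu_0\zeta''.$$
The function $\Xi$ is supported in $[-(j+2)b,(j+2)b]$, and $b^{3/2}\sup|\Xi|$ has uniform Gaussian tails.

Take $g=v-h(z)$ and let $z\to\infty$. The terms from $h(z)$ vanish by translation invariance. Thus $m_j=\sup_{t\le1}\mathbb E\Gamma_{v_t}[-jb,jb]$ satisfies
$$m_j\le\tfrac12m_{j+2}+Ce^{-cb^3}\qquad\text{when }(j+1)b\le R.$$
Iterate, using $m_j\le1$. ∎

## 3. Order-preserving lattice systems

Fix a log-concave law $\pi$ of mean zero and variance one, with a density or on a coset of $a\mathbb Z$. Heights $h:\mathbb Z\to\mathbb R$ have increments $\eta(x)=h(x)-h(x-1)$. Let $\mathfrak m$ be the product of Lebesgue measure for $h(0)$ and $\pi^{\mathbb Z}$ for the increments. In the lattice case we only compare height functions whose difference lies in $a\mathbb Z$.

An *update* is a translation-covariant rule of bounded range and bounded rate that commutes with adding constants. A *local* update has one Poisson clock per site. A *parallel* update has a single clock, and changes each height by a centred function of nearby increments and nearby i.i.d. labels. In either case the change of one height must be tame under $\pi^{\mathbb Z}$.

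An *admissible family* consists of a generator $L$ and local updates $S_k$, $k\ge1$. The generator $L$ is a finite sum of updates plus a constant vertical drift. Write $L_\kappa=L+\kappa S_k$. We require the following, with bounds uniform in $k$ except in (A4).

- **(A1)** $\mathfrak m$ is invariant for $L$ and reversible for $S_k$. The time reversal $L^*$ has the same form as $L$.
- **(A2)** For large $k$ and $\kappa\in[k,2k]$, both $L_\kappa$ and $L_\kappa^*$ preserve the stochastic order of height functions.
- **(A3)** For these $k,\kappa$,
$$L_\kappa h(x)=w_x+\kappa\sum_yr(y)\big(h(x+y)-h(x)\big).$$
Here $r$ is fixed, symmetric and finitely supported, with $\sum y^2r(y)=1$. The $w_x$ are translates of a tame function $w$ of boundedly many increments. If $\Sigma$ is the sum of these increments, then
$$\mathbb Ew=\mathbb E[w\Sigma]=0,\qquad\mathbb E[w\Sigma^2]=\lambda\in\{0,1\}.$$
The same holds for $L_\kappa^*$ with $-\lambda$.
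- **(A4)** Let $\mathcal D_k$ be the Dirichlet form of $S_k$ on $L^2(\mathfrak m)$. For one of the two norms $\|G\|_*^2=\|G\|^2$ and $\|G\|_*^2=\|G\|^2+\mathcal D_k(G)$,
$$\sup_t\|e^{tL}G\|_*^2+\int_0^\infty\mathcal D_k(e^{tL}G)\,dt\le C_k\|G\|_*^2 .$$

In this section $k,\kappa$ are as in (A2), and the process is stationary.

Let $\partial_y$ denote differentiation in the direction that raises all heights at sites $x\ge y$. In the lattice case use the forward difference quotient, at those $y$ where raising is possible. Let $\mathcal V(G)$ be the supremum norm plus the total variation of $y\mapsto\partial_yG$. If $v$ is nondecreasing and equivariant, then $\partial_yv$ lies in $[0,1]$ and is nonincreasing in $y$. Hence $\mathcal V(v)\le2$.

**Lemma 4.** *Let $G$ be invariant.*

*(i) For finitely supported $\varphi$,*
$$\big|\mathbb E[G\,L_\kappa\langle h,\varphi\rangle]\big|\le(\|\varphi\|_2+\kappa\|\nabla\varphi\|_1)\,\mathbb E[\mathcal V(G)\,\Xi],$$
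*where $\Xi$ is tame and does not depend on $G$.*

*(ii) Fix $\varphi\in C_c^\infty$ and $\delta\in(0,1)$. Let $\eta_x^+$ and $\eta_x^-$ be the averages of the $n=\lfloor\delta N\rfloor$ increments just right and just left of the range of $w_x$. As $N\to\infty$,*
$$\Big|\mathbb E\Big[G\sum_x\varphi(\tfrac xN)\big(w_x-\tfrac\lambda2\eta_x^+\eta_x^-\big)\Big]\Big|\le(C\delta^{1/4}+o(1))\big(\sqrt N\|\mathcal V(G)\|_2+\|G\|_2\big).$$

*Proof.* For a centred function $f$ of one increment, put $Tf(y)=\pi(y)^{-1}\int_{(y,\infty)}f\,d\pi$, with an extra factor $a$ in the lattice case. Then $\mathbb E[Gf]=\mathbb E[\partial G\cdot Tf]$. By log-concavity, the smaller tail of $\pi$ at $y$ is at most $C\pi(y)$. Hardy's inequality therefore bounds $T$ on $L^p$, uniformly for $p\ge2$. Put $\tau=T(\mathrm{id})$, so that $\mathbb E\tau=1$.

Applying this to the martingale differences of a centred local function $f$ gives
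$$\mathbb E[Gf]=\sum_i\mathbb E[\partial_iG\cdot f^{(i)}].$$
The $f^{(i)}$ have the same range as $f$, and are tame if $f$ is. Write $f'=\sum_if^{(i)}$. The choices $G=\Sigma$ and $G=\Sigma^2$ show that $\mathbb Ew'=0$ and $\mathbb Ew''=\mathbb E[w'\Sigma]=\lambda/2$.

Summation by parts gives
$$\Big|\sum_y\beta_y\,\partial_yG\Big|\le C\,\mathcal V(G)\sup_z\Big|\sum_{y\le z}\beta_y\Big|. \tag{4}$$
For $\sum\varphi(x)w_x$, the partial sums in (4) are $\sum_{x\le z}\varphi(x)w_x'$ plus boundedly many terms near $z$. The summands are centred and finitely dependent. The Doob and Burkholder inequalities bound the supremum by $\|\varphi\|_2$ times a tame variable. The other part of $L_\kappa\langle h,\varphi\rangle$ is $\kappa\sum c(y)\eta(y)$, where $\|c\|_1\le C\|\nabla\varphi\|_1$ by symmetry of $r$. This proves (i).

For (ii), make the successive replacements
$$w_x\ \to\ w_x'\eta_x^+\ \to\ w_x''\eta_x^+\eta_x^-\ \to\ \tfrac\lambda2\eta_x^+\eta_x^- .$$
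In each of the first two, integrate by parts in the local function on the left and in the new average on the right. Apply (4), and write $\tau=1+(\tau-1)$.

With $\tau$ replaced by 1, the contributions to the partial sum up to $z$ cancel unless $|x-z|\le n+C$. Let $z$ range over a block of length $n$. The remaining sum has supremum $O(\sqrt n)$ in $L^4$. In the first replacement this follows from the maximal inequality, since the weights have bounded variation in $x$. In the second it follows from $\|\eta_x^+\|_8=O(n^{-1/2})$. There are $O(1/\delta)$ blocks, giving $O(\delta^{1/4}\sqrt N)$.

The terms containing $\tau(\eta(y))-1$ form a martingale in the first replacement and a reverse martingale in the second. There are $O(N)$ of them, each $O(n^{-1/2})$ in $L^2$. They contribute $O(\delta^{-1/2})=o(\sqrt N)$.

Finally, the variables $(w_x''-\lambda/2)\eta_x^+\eta_x^-$ are orthogonal at sites $x<x'$ with disjoint ranges. To see this, expand $\eta^-_{x'}$ into single increments. In each term, either $\eta_x^-$ or $w''_x-\lambda/2$ is independent of all other factors. The last error thus has $L^2$ norm $O(\sqrt N/n)=o(1)$. ∎

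**Lemma 5.** *(i) For $X=b^{-1}\sum_{x=1}^b(h_t-h_0)(x)$,*
$$\|X\|_p^2\le(Cp)^C\big(1+t(b^{-1/2}+\kappa/b)\big).$$
*(ii) Let $v$ be a nondecreasing equivariant function of the heights in $[-b/2,b/2]$, with $b\ge C$. Then $G=e^{tL_\kappa^*}v-h(0)$ satisfies*
$$\mathbb E\operatorname{Var}\big(G\mid\eta(y),\,|y|\le2b\big)\le Ct(b^{-1/2}+\kappa/b).$$
*The same holds for the forward semigroup.*

*Proof.* (i) Let $p$ be even and put $G=\mathbb E[X^{p-1}\mid h_t]$. Run the reversed process from $h_t$ and from its raised versions, coupled in order. Both averages in $X$ are then monotone in the raising point, and vary by at most the amount raised. Hence
$$\mathcal V(G)\le Cp\,\mathbb E[(|X|+C)^{p-2}\mid h_t].$$

In Dynkin's formula for $X^p$, Lemma 4(i) bounds the first-order term. A jump $J$ of $X$ leaves a remainder at most $p^2J^2(|X|+|J|)^{p-2}$. The sum over clocks of rate times $\|J\|_p^2$ is at most $(Cp)^C(1+\kappa)/b$. By Hölder's inequality,
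$$\tfrac d{dt}\|X\|_p^p\le(Cp)^C(b^{-1/2}+\kappa/b)\big(\|X\|_p+(Cp)^C\big)^{p-2}.$$
When $\|X\|_p\ge p(Cp)^C$, the last factor is at most $e\|X\|_p^{p-2}$. This proves (i).

(ii) Let $\zeta$ be odd and piecewise linear. On the positive axis it is 0 on $[0,b]$, 1 on $[2b,B]$, and 0 beyond $2B$. Put $Y=\sum\zeta(y)\eta(y)$ and
$$m(t)=\mathbb E[(v(h_0)-h_t(0))Y(h_t)]=\mathbb E[GY].$$
Then $m(0)=0$. In Dynkin's formula, the terms involving changes of $h_t(0)$ have mean zero by independence. Thus $m'(t)=\mathbb E[G\,L_\kappa Y]$, which is at most $C(b^{-1/2}+\kappa/b)$ uniformly in $B$.

As a function of $\eta(y)$, $G$ is 1-Lipschitz and monotone, with the sign of $y$. Its expected variance in that coordinate is therefore at most $\operatorname{sgn}(y)\mathbb E[G\eta(y)]$. Apply the Efron–Stein inequality and let $B\to\infty$. ∎

Now rescale: $h^N_t(x)=N^{-1/2}h_{N^{3/2}t}(Nx)$, interpolated linearly, with semigroup $P^N$. Realise the time-zero walks on one space so that $h^N\to h$ locally uniformly.

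**Proposition 6.** *Let $\lambda=1$, $N\to\infty$ and $\kappa/\sqrt N\to\nu_0\le1$. Along a subsequence, $h^N$ converges at finitely many times to a flow of viscosity $\nu_0$. If $F$ is invariant or equivariant and $F(h^N)\to F(h)$ in $L^2$, then $P_t^NF(h^N)\to P_tF(h)$ in $L^2$. For $\lambda=0$ the same holds with $\mathcal A$ deleted from (F3).*

*Proof.* Donsker's theorem and Lemma 5(i) give tightness at each time and asymptotic equicontinuity in probability. They give a subsequential limit satisfying (F2).

Let $v\in\mathcal T_0$. By Lemma 5(ii), $P_t^Nv$ is within $O(R^{-1/4})$ in $L^2$ of its conditional expectation $v^N$ given the heights in $[-R,R]$. This function is nondecreasing and equivariant. It extends with these properties to $C[-R,R]$ by
$$h\mapsto\sup_{h'}\{v^N(h')+\min(h-h')\},$$
where $h'$ runs over discrete paths and the minimum is over lattice sites. The extensions are 1-Lipschitz and bounded at 0. By Arzelà–Ascoli they have limit points, which belong to $\mathcal T$.

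Thus $P_t^Nv(h^N)$ is precompact in $L^2$, with limit points in $\mathcal T$. The limiting two-time law identifies each limit point as $P_tv$. Density and contractivity extend this convergence to $F$. The same argument applies backwards in time. This proves (F1), and the Markov property passes to the limit.

For (F3), first let $g$ be a difference of elements of $\mathcal T_0$, and expand $N^{3/2}L_\kappa u$ by Taylor's formula. Lemma 4(ii) and (2) show that the terms containing $w$, paired with $P_s^{N*}g$, converge to $\lambda\mathcal A(g_s,u)$.

The coefficients of $\langle h^N,\varphi_i\rangle$ have $\ell^2$ norm $O(1/N)$. So the second-order terms from $L$ and all third-order terms vanish. By the law of large numbers, the remaining terms converge in $L^2$ to
$$\frac{\nu_0}2\Big(\sum_iU_i\langle h,\varphi_i''\rangle+\sum_{i,j}U_{ij}\langle\varphi_i,\varphi_j\rangle\Big).$$
The constant in the second sum is fixed by stationarity, namely $\mathbb E L_\kappa\langle h,\varphi\rangle^2=0$ when $\sum\varphi=0$. By Gaussian integration by parts, the pairing of this expression with $g_s$ is $-\nu_0\mathcal E(g_s,u)$. The uniformity in (2) extends (F3) to all of $\mathcal B$. ∎

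## 4. The Hopf–Cole identity

For $\nu>0$ and nonzero $\psi\ge0$, let $p_\psi$ be the probability density proportional to $e^{h/\nu}\psi$. Put
$$u_\psi=\nu\log\int e^{h/\nu}\psi,\qquad q_\psi=\frac{\nu^2}2\,\frac{\int e^{h/\nu}\psi''}{\int e^{h/\nu}\psi}-\frac12\int p_\psi^2+\frac1{24\nu^2}.$$
The parameter $\nu$ need not be the viscosity of the flow.

**Lemma 7.** *For $\psi\in C_c^2$ and $g\in\mathcal B$,*
$$\mathbb E[g(P_tu_\psi-u_\psi)]=\int_0^t\mathbb E\Big[g_sq_\psi+\frac{\nu-\nu_0}2\int p_\psi\,d\Gamma_{g_s}\Big]ds. \tag{5}$$

*Proof.* Let $\alpha_\delta$ be an even smooth mollifier supported in $[-\delta,\delta]$, with distribution function $\theta_\delta$. Put $c_\delta=\int\alpha_\delta^2$, $h_\delta=\alpha_\delta*h$, $u=u_\psi(h_\delta)$ and $p=p_\psi(h_\delta)$. By Riemann sums, (F3) applies to $u$, with $u'=\alpha_\delta*p$ and
$$2\mathcal A(g,u)=\int\mathcal N\big(gp(x),\alpha_\delta(\cdot-x)\big)\,dx.$$
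Integration by parts gives
$$\mathcal N(G,\alpha_\delta(\cdot-x))=\mathbb E[G(h_\delta'(x)^2-c_\delta)]+\mathbb E\int J_x\,d\Gamma_G,$$
where
$$J_x(y)=\int_{-\infty}^y\alpha_\delta(z-x)\big(dh(z)-h_\delta'(x)\,dz\big).$$

The function $J_x$ is supported in $[x-\delta,x+\delta]$ and has size $\delta^{-1/2}$. So $\sup_y\int p(x)|J_x(y)|\,dx\to0$ in all moments. In
$$\Gamma_{gp(x)}=p(x)\Gamma_g+\nu^{-1}g\,p(x)\big(\alpha_\delta(y-x)-u'(y)\big)dy,$$
only the term containing $\alpha_\delta$ therefore contributes to the limit of the $J_x$ integral.

Now $\int\alpha_\delta(y-x)J_x(y)\,dy=-n'(x)$, where
$$n(x)=\tfrac12\int\big(\theta_\delta(1-\theta_\delta)\big)(z-x)\,dh(z).$$
Since $n$ has size $\sqrt\delta$, we have $-\int pn'=\nu^{-1}\int p\,h_\delta'n+o(1)$. The process $h_\delta'n$ is stationary and $2\delta$-dependent, with bounded moments. Its mean is $\frac12\int_0^1\theta(1-\theta)\,d\theta=\frac1{12}$. Hence
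$$2\mathcal A(g,u)=\mathbb E\Big[g\Big(\int p\,(h_\delta')^2-c_\delta+\frac1{12\nu^2}\Big)\Big]+o(1).$$
Another integration by parts gives
$$-2\nu\mathcal E(g,u)=\mathbb E\Big[g\Big(\nu\int p\,h_\delta''+c_\delta-\int (u')^2\Big)\Big].$$
Add these formulas and use $\nu^2(e^{h_\delta/\nu})''=((h_\delta')^2+\nu h_\delta'')e^{h_\delta/\nu}$. We get $(\mathcal A-\nu\mathcal E)(g,u)\to\mathbb E[gq_\psi]$. The errors are uniform when $g$ is replaced by $g_s$, and (5) follows. ∎

We also need positive random $\psi$, independent of $h$. Call $\psi$ *regular* if:

- the oscillations of $\log\psi$ on unit intervals have uniform Gaussian tails;
- $\log\psi(0)$ has all moments;
- $\mathbb P(\nu\log\psi(x)>-|x|/3)\le Ce^{-c|x|}$.

For such $\psi$ and $|x|\le n+1$, the ratio $e^{h(x)/\nu}\psi(x)/\int_{-n}^ne^{h/\nu}\psi$ has a bound independent of $n$ whose moments decay faster than any power of $|x|$. To see this, restrict the denominator either to a unit interval near $x$ or to $[-1,1]$.

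Cutoffs and dominated convergence therefore extend (5) to smooth regular $\psi$ for which $\psi'/\psi$ and $\psi''/\psi$ have uniformly bounded moments. The same bound justifies removing mollifiers below.

### The defect

Fix a smooth even convex $V$, with $V=0$ on $[-1,1]$ and $|V'|=1$ outside a compact set. Let $A$ be another Brownian motion, independent of everything else, and put $Y=h+A-V$. Let $p^\nu$ be the probability density proportional to $e^{Y/\nu}$. Define
$$f^\nu=\mathbb E_A\,\nu\log\int e^{Y/\nu},\qquad q^\nu=\mathbb E_A\int p^\nu b_\nu,$$
where
$$2b_\nu(x)=V'(x)^2-\nu V''(x)-\int_{-\infty}^xV''dA .$$
Put $f^0=\mathbb E_A\max Y$ and $q^0=\mathbb E_Ab_0(\operatorname{argmax}Y)$. For $\nu\ge0$ let
$$D^\nu=P_1f^\nu-f^\nu-\int_0^1P_sq^\nu\,ds.$$
The *defect* of the flow is $d(P)=\|D^0\|_2$.

**Proposition 8.** *For $\nu>0$ and $g\in\mathcal B$,*
$$\mathbb E[gD^\nu]=\frac{\nu-\nu_0}2\int_0^1\mathbb E\int p^\nu\,d\Gamma_{g_t}\,dt. \tag{6}$$

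*Proof.* Apply (5) to $\psi=e^{(A_\delta-V)/\nu}$, where $A_\delta=\alpha_\delta*A$. With $p=p_\psi$,
$$2q_\psi=\int p\big[(A_\delta'-V')^2+\nu(A_\delta''-V'')\big]-\int p^2+\frac1{12\nu^2}.$$
Let $R=\alpha_\delta*\alpha_\delta$, with distribution function $\Theta$. Let $\frac12-m(x)$ and $s(x)$ be the mean and variance of $\Theta(\cdot-x)$ under $p$. Gaussian integration by parts in $A$ gives, at each $x$,
$$\begin{aligned}\mathbb E_A[pA_\delta']&=\nu^{-1}\mathbb E_A[pm],\\ \mathbb E_A[p((A_\delta')^2-R(0))]&=\nu^{-2}\mathbb E_A[p(m^2-s)],\\ \mathbb E_A[\nu pA_\delta'']&=\mathbb E_A[p(R*p-R(0))].\end{aligned}$$

Let $F$ be the distribution function of $p^\nu$. As $\delta\to0$, we have $m\to F-\frac12$ and $s\to F(1-F)$. Thus $\int p(m^2-s)\to-\frac1{12}$, and
$$2\mathbb E_Aq_\psi\to\mathbb E_A\Big[\int p^\nu((V')^2-\nu V'')-\nu^{-1}\int V''F(1-F)\Big].$$
One more integration by parts gives
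$$\nu^{-1}\mathbb E_A\int V''F(1-F)=\mathbb E_A\int p^\nu(x)\int_{-\infty}^xV''dA\,dx.$$
So $\mathbb E_Aq_\psi\to q^\nu$. ∎

**Lemma 9.** *For small $\nu$:*

*(i) With probability $1-O(\nu^k)$ for every $k$,*
$$\nu^2|\log\nu|^{-C}\le\int e^{(Y-\max Y)/\nu}\le\nu^2|\log\nu|^C.$$
*Also $\|\sup p^\nu\|_k\le C_k\nu^{-3}$.*

*(ii) $\|D^\nu-D^0\|_2\le C\nu^c$.*

*(iii) For $0<s\le1$, we have $|q^\nu-s^{-1}(f^{\nu,s}-f^\nu)|\le Cs/\nu$, where*
$$f^{\nu,s}=\mathbb E_A\,\nu\log\int e^{(Y+sb_\nu)/\nu}.$$
*The functionals $f^{\nu,s}$ lie in $\mathcal T$ and are bounded in $L^2$.*

*Proof.* Put $\Lambda=|\log\nu|$. Outside an event of probability $Ce^{-c\Lambda^2}$, we have $Y(x)\le-|x|/2$ for $|x|\ge\Lambda^2$. The lower bound in (i) follows from the Brownian modulus of continuity. The moment bound follows because the $\frac13$-Hölder constant near the maximum has all moments.

For the upper bound, put $a=\nu\Lambda^2$. It suffices to show that $\{Y\ge\max Y-a\}$ has measure at most $\Lambda^2a^2$. Otherwise, apart from the exceptional event for the modulus, some $x_0\in\nu^2\mathbb Z$ with $|x_0|\le\Lambda^2+1$ has the following property. To its right, $Y$ never exceeds $Y(x_0)+2a$, yet spends time $\Lambda^2a^2$ above $Y(x_0)-2a$. From each visit above the lower level, $Y$ has probability at least $c$ of passing the upper level within time $a^2$. The strong Markov property and a union bound prove (i).

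It follows that $\|f^\nu-f^0\|_2\le C\nu\Lambda$. Next, the maxima of $Y$ on the two sides of a fixed interval of length $\delta$ differ by a variable with density at most $C\delta^{-1/2}$. Take $\delta=\nu^{1/8}$ and use a union bound. With probability $1-O(\nu^c)$, every point with $Y\ge\max Y-\sqrt\nu$ is within $2\delta$ of the maximiser. Since $b_0$ is Hölder continuous, $\|q^\nu-q^0\|_2\le C\nu^c$. Contractivity gives (ii).

Part (iii) is Taylor's formula in $s$. ∎

A flow of small positive viscosity has $D^{\nu_0}=0$ by (6). Hence
$$d(P)\le C\nu_0^c\qquad(\nu_0>0). \tag{7}$$

## 5. A small defect improves with the scale

For an inviscid flow and $v\in\mathcal T$, define the nonnegative *overlaps*
$$o_\nu(v)=\frac\nu2\,\mathbb E\int p^\nu\,d\Gamma_v,\qquad O_\nu(v)=\int_0^1o_\nu(v_t)\,dt .$$

**Theorem 10.** *There are $C_0,c_0,\ell_0>0$ with the following property. If $P$ is inviscid, $\ell\le\ell_0$ and $d(P^{(\ell)})\le|\log\ell|^{-C_0}$, then*
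$$d(P)\le\ell^{c_0},\qquad O_\ell(v)\le(1+\|v\|_2)\,\ell^{c_0}\quad(v\in\mathcal T).$$

In this section $\Lambda=|\log\ell|$, and *negligible* means $O(\ell^k)$ for every $k$. An event is *overwhelming* if its complement has negligible probability. Set
$$r=\ell^{3/2},\qquad\sigma=\sqrt\ell\,\Lambda^{C_1},\qquad\nu_1=\sigma\Lambda^4,$$
where $C_1$ is a large constant.

**Lemma 11.** *Uniformly in $w\in\mathcal T$,*
$$\frac1r\int_0^ro_\ell(w_s)\,ds\le\Lambda^C\big(d(P^{(\ell)})+\ell^c\big)\,o_{\nu_1}(w)+\text{negligible}.$$

*Proof.* All measures below have total variation bounded by a power of $1/\ell$, and the suprema of all densities have polynomially bounded moments. We may therefore discard events of negligible probability by Hölder's inequality. We omit negligible errors from the displays.

The region $|x|>\Lambda^2$ contributes negligibly. Fix $x_0\in\ell\mathbb Z$ with $|x_0|\le\Lambda^2$. Let $I\subset K\subset J\subset J^+$ be intervals centred at $x_0$, with half-lengths
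$$\ell,\qquad\ell\Lambda^2,\qquad\ell\Lambda^4,\qquad\sigma^2\Lambda^4.$$
Choose $C_1$ so that, for each $s\le r$, the following are overwhelming:

- $h$ and $A$ oscillate by at most $\sigma/10$ on $J$;
- $|h_s-h_0|\le\sigma/10$ on $[-10\Lambda^2,10\Lambda^2]$.

The second follows from (3) on a grid of mesh $\ell$ and the Brownian modulus at both times.

*Step 1: localise the density.* Let $A^\circ$ be $A$ with its increments in $J$ deleted. Let $x_-$ be the left endpoint of $J$, and define
$$z=(h+A^\circ-V)(x_-),\qquad z'=\sup_{y\notin\operatorname{int}J}(h+A^\circ-V)(y),\qquad\gamma=z'-z .$$
For fixed $A^\circ$, both $z$ and $z'$ belong to $\mathcal T$ and have no influence inside $J$. With overwhelming probability the supremum is attained in $[-10\Lambda^2,10\Lambda^2]$. On $\{\gamma>\sigma\}$ we have $Y\le\max Y-\sigma/2$ on $I$, so $p^\ell$ is negligible there.

Put $V_\ell(y)=\sqrt\ell\,V((y-x_0)/\ell)$. Let $\tilde p$ be the density proportional to $e^{(h+A-V_\ell)/\ell}$, and let $\bar p=\mathbb E_A\tilde p$. Both are negligible outside $K$. For $x\in I$ we have $V_\ell(x)=0$ and
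$$V(y)-V(x)\le|y-x|\le V_\ell(y)+C\ell .$$
Thus $p^\ell\le C\tilde p/\int_J\tilde p$ on $I$. Given $h$, this ratio is independent of $A^\circ$. With overwhelming probability it is at most $2\tilde p$. Hence
$$\mathbb E\int_Ip^\ell\,d\Gamma_{w_s}\le C\,\mathbb E\Big[1_{\gamma\le\sigma}\int_I\bar p\,d\Gamma_{w_s}\Big]. \tag{8}$$

*Step 2: move the indicator to time zero.* Let $\bar w$ be the conditional expectation of $w$ given the heights outside $\operatorname{int}J$. It belongs to $\mathcal T$, because the path inside is the linear interpolation plus an independent bridge.

Let $\zeta:\mathbb R\to[0,1]$ be Lipschitz, equal to 1 on $(-\infty,2]$ and 0 on $[3,\infty)$. With $[\,\cdot\,]$ denoting truncation to $[-1,1]$, put
$$G=\zeta(\gamma/\sigma)\,[w-\bar w],\qquad G'=w-\bar w-G .$$
Both are nondecreasing in $w$ and $C/\sigma$-Lipschitz in $(\bar w,z,z')$. Adding $C\sigma^{-1}(\bar w+z+z')$ to either gives a positive multiple of an element of $\mathcal T$. In particular $G,G'\in\mathcal B$.

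Apply (F1), and Lemma 3 at scale $\ell$. The measure $\Gamma_{\bar w_s}$ and the negative parts of $\Gamma_{G_s}$ and $\Gamma_{G_s'}$ all have negligible expected mass on $K$.

Let $a\ge0$ be a smooth bump equal to 1 on $I$ and supported in the interval twice as large. Adding multiples of $a$ to $h$ does not change $\gamma$. So
$$\mathbb E\Big[1_{\gamma\le\sigma}\int a\,d\Gamma_{G_s'}\Big]=\mathbb E\Big[1_{\gamma(h_s)\le\sigma}\,G'(h_0)\int a'\,dh_s\Big].$$
This is negligible. Indeed, with overwhelming probability, $|w-\bar w|\le1$ and $\gamma(h_s)\le\sigma$ implies $\gamma(h_0)\le2\sigma$. These conditions force $G'(h_0)=0$.

Since $w=\bar w+G+G'$, we may replace $w_s$ by $G_s$ on the right of (8). The negative part of $\bar p\,\Gamma_{G_s}$ is negligible on the whole line. Therefore
$$\mathbb E\int_Ip^\ell\,d\Gamma_{w_s}\le C\,\mathbb E\int\bar p\,d\Gamma_{G_s}.$$

For fixed $A^\circ$, apply (6) to $P^{(\ell)}$, centred at $x_0$, with $\nu=\sqrt\ell$. Let $\tilde D$ be the corresponding functional $D^{\sqrt\ell}$. After scaling back,
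$$\frac\ell2\int_0^r\mathbb E\int_Ip^\ell\,d\Gamma_{w_s}\,ds\le C\sqrt\ell\;\mathbb E[G\tilde D]. \tag{9}$$
By Lemma 9(ii), $\|\tilde D\|_2\le\varepsilon:=d(P^{(\ell)})+\ell^c$.

*Step 3: decouple $\tilde D$.* Up to a negligible $L^2$ error, $\tilde D$ depends only on the increments in $K$. To see this, use Lemma 9(iii) with $s$ an arbitrarily high power of $\ell$, and restrict the integrals defining $f^\nu,f^{\nu,s}$ to the middle half of $K$. Lemma 3 and the Gaussian Poincaré inequality then show that their images under the semigroup depend negligibly on increments outside $K$.

Let $\mathcal O$ be generated by $A^\circ$, the increments of $h$ outside $J$, and its total increment across $J$. With overwhelming probability, this total is at most $\Lambda|J|^{1/2}$ in absolute value. Since $|K|=\Lambda^{-2}|J|$, the conditional law of the increments in $K$ then has a density bounded in $L^2$ with respect to Wiener measure. Thus the localised $\tilde D$ satisfies
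$$\mathbb E[\,|\tilde D|\mid\mathcal O\,]\le C\varepsilon$$
on an overwhelming event.

Take a smooth $\phi$ with $1_J\le\phi\le1_{J^+}$ and $\|\phi'\|_2\le C/(\sigma\Lambda^2)$. First let $w\in\mathcal T_0$. Let $\hat h$ be $h$ interpolated linearly across $J$, and put
$$\omega=w(\hat h+\sigma\phi)-w(\hat h-\sigma\phi).$$
This is $\mathcal O$-measurable. The bridge $h-\hat h$ is independent of $\mathcal O$, and is bounded by $\sigma$ with overwhelming probability. Monotonicity gives, up to negligible errors,
$$|w-\bar w|\le\omega\le w(h+2\sigma\phi)-w(h-2\sigma\phi).$$
Since $\gamma$ is $\mathcal O$-measurable,
$$\mathbb E|G\tilde D|\le C\varepsilon\,\mathbb E\big[1_{\gamma\le3\sigma}\big(w(h+2\sigma\phi)-w(h-2\sigma\phi)\big)\big]. \tag{10}$$
This extends to $w\in\mathcal T$ by bounded convergence.

*Step 4: recover the coarse overlap.* Apply (1) to the difference in (10). The shifts $s\phi$ with $|s|\le2\sigma$ have Cameron–Martin densities at most 2 with overwhelming probability. They change $\gamma$ by at most $2\sigma$. So the right side of (10) is at most
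$$C\varepsilon\sigma\,\mathbb E[1_{\gamma\le5\sigma}\Gamma_w(J^+)].$$

On $\{\gamma\le5\sigma\}$, with overwhelming probability, $Y\ge\max Y-\nu_1$ throughout $J^+$. Lemma 9(i) then gives $p^{\nu_1}\ge\nu_1^{-2}\Lambda^{-C}$ on $J^+$. Since $\sqrt\ell\,\sigma\nu_1\le r\Lambda^C$, the left side of (9) is at most
$$\Lambda^C\varepsilon\,r\,\nu_1\,\mathbb E\int_{J^+}p^{\nu_1}\,d\Gamma_w .$$
Sum over $x_0$. Each point belongs to at most $\Lambda^C$ of the intervals $J^+$. ∎

*Proof of Theorem 10.* Apply Lemma 11 to $w=v_t$ and integrate over $t\in[0,1]$. This bounds $\int_r^1o_\ell(v_t)\,dt$. By Lemma 9(i), the interval $[0,r]$ contributes at most $r\ell^{-1}\Lambda^C$. For large $C_0$ and small $\ell$, we get
$$O_\ell(v)\le\tfrac12O_{\nu_1}(v)+\ell^c. \tag{11}$$

Put $x_1=2\Lambda^2$. By Lemma 3, $O_\nu(h(x_1))$ is negligible for $\nu\in\{\ell,\nu_1\}$. For both values, (6) and Lemma 9(ii) therefore give
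$$O_\nu(v)=\mathbb E[(v-h(x_1))D^0]+O\big((1+\|v\|_2)\ell^c\big). \tag{12}$$
So the two overlaps in (11) differ by $O((1+\|v\|_2)\ell^c)$. This proves the bound on $O_\ell(v)$.

It also follows from (12) that
$$|\mathbb E[(v-v')D^0]|\le C(1+\|v\|_2+\|v'\|_2)\ell^c.$$
Use Lemma 9(ii)–(iii) with $\nu=\theta$ and $s=\theta^2$, together with (F1). They show that $D^0$ is within $C\theta^c$ in $L^2$ of $C\theta^{-2}(v-v')$, for some $v,v'\in\mathcal T$ of bounded norm. Since $D^0$ is bounded in $L^2$,
$$\|D^0\|_2^2\le C\theta^c+C\theta^{-2}\ell^c.$$
Take $\theta$ to be a small power of $\ell$. ∎

## 6. Uniqueness

**Proposition 12.** *There is at most one inviscid flow with $d(P^{(\ell)})=0$ for all $\ell>0$.*

*Proof.* We use duality with the stochastic heat equation
$$\partial_t\psi=\tfrac\nu2\psi''+\tfrac1{24\nu^3}\psi+\nu^{-1/2}\psi\,\dot W,$$
driven by an independent space-time white noise. We need the following standard facts.

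- Its Green's function $Z_t(x,y)$ is totally positive and symmetric in law. Its ratio to the heat kernel has all positive and negative moments, uniformly for $t\le1$ at fixed $\nu$ [AJRS, MF].
- Standard Brownian motion with any drift is stationary for $\nu\log\psi$, modulo constants [BG, FQ].

Start from $\psi_0=e^{(A-U)/\nu}$, where $U$ is Lipschitz and $U(x)\ge|x|-C$. Total positivity preserves monotonicity of ratios of solutions. So the increments of $\nu\log\psi_t$ lie between those of two Brownian motions with drifts $\pm\operatorname{Lip}U$. Together with the first moment given $A$ and Jensen's inequality, this shows that $\psi_t$ is regular, uniformly for $t\le1$. It also gives
$$\Big\|\sup_{[j,j+1]}p_{\psi_t}\Big\|_4\le C\nu^{-C}\qquad(j\in\mathbb Z), \tag{13}$$
with constants depending only on $\operatorname{Lip}U$.

*Duality.* Let $\psi^\delta=\alpha_\delta*\psi$. For fixed $h$, Itô's formula shows that $u_{\psi_s^\delta}(h)$ has drift
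$$q_{\psi_s^\delta}+\frac{\int(e^{h/\nu}\psi_s^\delta)^2-\int((\alpha_\delta*e^{h/\nu})\psi_s)^2}{2\,(\int e^{h/\nu}\psi_s^\delta)^2}.$$
The second term tends to zero by continuity and regularity. Differentiate
$$t\mapsto\mathbb E\big[g(h_0)\big(u_{\psi^\delta_{T-t}}(h_t)-h_0(0)\big)\big]$$
using (5). The $q$ terms cancel. Letting $\delta\to0$ gives, for every flow and $T\le1$,
$$\mathbb E\big[g\,(P_Tu_{\psi_0}-u_{\psi_T})\big]=\frac{\nu-\nu_0}2\int_0^T\mathbb E\int p_{\psi_{T-t}}\,d\Gamma_{g_t}\,dt. \tag{14}$$

*Locality of the dual.* Flows of every viscosity $\nu\in(0,1]$ exist, by Proposition 6 applied to a family from §8. For such a flow the right side of (14) vanishes. Taking $U=n|\cdot-x|$ and $n\to\infty$ gives
$$P_Th(x)=\mathbb E_Z\,\nu\log\int Z_T(x,y)e^{h(y)/\nu}dy.$$
The influence of this functional is the average of the probability measure proportional to $Z_T(x,y)e^{h(y)/\nu}dy$. By Lemma 3, its expected mass at distance more than $R$ from $x$ is at most $Ce^{-cR^{3/4}}$, uniformly in $\nu,T\le1$.

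*The overlap vanishes.* Now let $P$ be as in the statement. Fix
$$U_0(x)=\min_i\{n\,k(x-x_i)-a_i\},\qquad k(x)=\sqrt{1+|x|}\,\log(1+|x|),$$
with finitely many distinct $x_i$. Put $R=|\log\nu|^2$. Let $U=U_0$ on $[-R,R]$, continued outwards with slope one. For $v\in\mathcal T_0$ we claim that $\mathbb EX\to0$ as $\nu\to0$, where
$$X=\nu\int_0^T\mathbb E_h\int p_{\psi_{T-t}}\,d\Gamma_{v_t}\,dt .$$

First replace $U_0$ by 0. Let $\tilde\psi\ge\psi$ be the stationary solution started from $e^{A/\nu}$. By locality of the dual, $\mathbb E[1-\psi_t(x)/\tilde\psi_t(x)]$ is smaller than every power of $\nu$ for $|x|\le R/2$.

For integers $|j|\le R/4$, let $p_j$ be the density proportional to $e^{(h-V(\cdot-j))/\nu}\tilde\psi_t$. It is a translate in law of $p^\nu$. On $[j-1,j+1]$,
$$p_{\psi_t}\le p_j\Big/\int p_j\,\psi_t/\tilde\psi_t .$$
The denominator exceeds $1/2$ except with probability smaller than every power of $\nu$. Theorem 10 bounds the contribution of each such interval by $C\sqrt R\,\nu^{c_0}$. Lemma 3 and (13) handle the exceptional events and the region $|x|>R/4$. Thus
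$$\mathbb EX\le C\nu^c,\qquad\|X\|_2\le C\nu^{-C}.$$

Restoring $U_0$ is a Cameron–Martin shift of $A$, with squared norm $\int_{-R}^R(U_0')^2=O(\log^3R)$. Every fixed moment of its density is $\nu^{-o(1)}$. Hölder's inequality and interpolation between the last two bounds prove the claim.

*Conclusion.* As $\nu\to0$, $\mathbb E_Au_{\psi_0}$ converges in $L^2$ to $u=\mathbb E_A\sup(h+A-U_0)$. The growth of $k$ ensures that these suprema have all moments. By (14), for $g$ a difference of elements of $\mathcal T_0$,
$$\mathbb E[g\,P_Tu]=\lim_{\nu\to0}\mathbb E[g\,u_{\psi_T}].$$
The right side does not depend on the flow.

Letting $n\to\infty$ determines $P_T$ on $\mathbb E_A\max_i(h(x_i)+A(x_i)+a_i)$. Derivatives in the $a_i$ give the conditional distribution functions of the increments of $h_T+A$. Gaussian convolution is injective, so the transition law of the increments is determined. Finally, (F2) gives
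$$h_T(0)-h_0(0)=\lim_{b\to\infty}\frac1b\int_0^b\big[(h_0(x)-h_0(0))-(h_T(x)-h_T(0))\big]dx$$
in $L^2$. So the increments determine the heights. ∎

## 7. Removing the added dynamics

**Theorem 13.** *For all admissible families with $\lambda=1$, the rescaled stationary process generated by $L$ converges in finite-dimensional distributions to one and the same flow. If $\lambda=0$, it converges to a Brownian motion constant in time.*

*Proof. Large $\kappa$.* Let $\lambda=1$. Define $d_N$ as we defined $d(P)$, using the semigroup $P^N$ of $L_\kappa$ and the rescaled walk. For a fixed path of sublinear growth, the maximiser of $Y$ is almost surely unique. Together with exponential tail bounds for the walks, this gives $L^2$ convergence of $f^0(h^N)$ and $q^0(h^N)$. So $d_N\to d(P)$ along the subsequences of Proposition 6.

Fix $\ell\le\ell_0$ such that $s^{c_0}\le\frac12|\log s|^{-C_0}$ for all $s\le\ell$. Put $\varepsilon_0=|\log\ell|^{-C_0}$. By (7), choose $B\ge1$ so that every flow with $0<\nu_0\le B^{-1/2}$ has defect at most $\varepsilon_0/2$. We claim that, for large $k$,
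$$d_N\le\varepsilon_0\qquad\text{for all }\kappa\in[k,2k]\text{ and }N\ge B\kappa^2. \tag{15}$$

Suppose this fails along $k\to\infty$. Repeatedly replacing $N$ by $\ell N$, we may assume that $d_N>\varepsilon_0$ and that either $\ell N<B\kappa^2$ or $d_{\ell N}\le\varepsilon_0$. A subsequential limit has $d(P)\ge\varepsilon_0$ and $\nu_0\le B^{-1/2}$. By the choice of $B$, it is inviscid. Then $N/\kappa^2\to\infty$, so the second alternative holds and $d(P^{(\ell)})\le\varepsilon_0$. Theorem 10 gives $d(P)\le\varepsilon_0/2$, a contradiction.

Fix such a $k$, and $\kappa\in[k,2k]$. The limit points as $N\to\infty$ form a scale-invariant set of inviscid flows. Let $d_*\le\varepsilon_0$ be the supremum of their defects. If $d_*>0$, choose $s\le\ell$ with $|\log s|^{-C_0}=d_*$. Theorem 10 at scale $s$ gives $d_*\le d_*/2$. Hence $d_*=0$, and Proposition 12 identifies the limit.

If $\lambda=0$, every limit at fixed $\kappa$ has $P_tu=u$ for linear functionals of the increments. Stationarity then gives $\mathbb E(u(h_t)-u(h_0))^2=0$. By (F2) the heights are constant in time too.

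*All $\kappa>0$.* Write $T_t^\kappa=e^{N^{3/2}tL_\kappa}$ and use the measure $N^{-1/2}\mathfrak m$. Let $G_0,\dots,G_n$ be compactly supported Lipschitz functions of finitely many rescaled heights. Consider
$$M_N(\kappa)=\big\langle G_0,\ T^\kappa_{t_1}G_1T^\kappa_{t_2}\cdots T^\kappa_{t_n}G_n\big\rangle .$$

The operator $S_k$ is self-adjoint and nonpositive. So the Trotter products $(e^{tL/j}e^{\kappa tS_k/j})^j$ are contractions, holomorphic in $\operatorname{Re}\kappa>0$. They converge for real $\kappa>0$. By Vitali's theorem, $M_N$ extends holomorphically to this half-plane, with a bound independent of $N$.

On $[k,2k]$, $M_N$ converges to a constant, the corresponding correlation of the limit process. By Vitali's theorem again, it converges to that constant for every $\kappa>0$.

*The case $\kappa=0$.* Put $e_t=e^{tL_\kappa}G-e^{tL}G$. Since $L$ is dissipative,
$$\tfrac d{dt}\|e_t\|^2\le-2\kappa\mathcal D_k(e_t)+2\kappa\,\mathcal D_k(e_t)^{1/2}\mathcal D_k(e^{tL}G)^{1/2}\le\tfrac\kappa2\mathcal D_k(e^{tL}G).$$
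By (A4), $\|e_t\|\le C_k\sqrt\kappa\,\|G\|_*$ for all $t$, first for local $G$ and then by approximation.

The forms $\mathcal D_k(G_i)$ are bounded in $N$, and
$$\mathcal D_k(FG)^{1/2}\le\|F\|_\infty\mathcal D_k(G)^{1/2}+\|G\|_\infty\mathcal D_k(F)^{1/2}.$$
So (A4) bounds the $*$-norms of all the functions $G_iT^0_{t_{i+1}}\cdots T^0_{t_n}G_n$. Telescoping gives $|M_N(\kappa)-M_N(0)|\le C\sqrt\kappa$, uniformly in $N$.

Let $N\to\infty$ and then $\kappa\to0$. These correlations determine the finite-dimensional laws of the heights relative to $h_0(0)$. ∎

## 8. The two classes of models

We first normalise. Centre the increments and divide heights by $\sqrt\chi$. If $\lambda\ne0$, multiply heights by $\operatorname{sgn}\lambda$ and divide the generator by $|\lambda|\sqrt\chi$. Remove the mean growth. Cancel the linear term of $\mathsf s$ by adding Poisson-timed global shifts $h\mapsto h(\cdot\pm1)$.

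These shifts commute with the dynamics and do not affect (A2) or (A4). By time $N^{3/2}$ their number fluctuates by $O(N^{3/4})$. This changes heights by $O(N^{3/8})=o(\sqrt N)$.

Under the tilted equilibria, the mean drift is now the normalised speed with its affine part removed. Differentiating twice in the tilt gives the three moment conditions of (A3). Time reversal changes the sign of the speed. It remains to construct $S_k$.

### Lattice gases

Bernoulli measure gives equal weight to configurations with equal particle numbers. So $L^*$ is obtained by transposing the jump rates of $L_0$.

Let $K$ be the time-one kernel of symmetric simple exclusion in the window of $L_0$. It acts on the heights in that window and fixes the two end heights. A *fibre* is a set of paths with given end heights.

**Lemma 14.** *For small $\delta>0$, the kernel $K+\delta L_0$ is stochastic and preserves the order of heights.*

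*Proof.* The kernel $K$ is strictly positive on each fibre, which gives stochasticity. The height order is generated by pairs $h\le h'$ that differ by one at a single site. Fix such a pair and an increasing event $E$. We show that either $1_E$ is constant on the union of their fibres, or $K(h,E)<K(h',E)$. Up to vertical translation there are finitely many cases, so this suffices.

Use the basic coupling, which preserves the height order. Suppose first that the site is interior. The particle configurations have two adjacent discrepancies, and each can exchange places with an ordinary particle or hole. So the coupling reaches, with positive probability, every ordered pair in the fibre that differs at one height. These pairs form a connected graph on the fibre.

Suppose next that the site is an endpoint. There is one discrepancy, and the coupling reaches every pair from the two fibres whose particle configurations differ at one site. These pairs form a connected graph on the union.

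In either case, if $1_E$ is not constant, some reachable pair has its lower element outside $E$ and its upper element in $E$. This gives the strict inequality. ∎

Let $S_k=S$ be a constant times the sum of the translates of $K-1$. Lemma 14, applied to $L$ and $L^*$, gives (A2).

Under symmetric exclusion, mean heights solve the discrete heat equation. Thus $Sh(x)=\sum_yr(y)(h(x+y)-h(x))$, with $r$ symmetric by reflection. Choose the constant so that $\sum y^2r(y)=1$. This gives (A3).

The form of $S$ is bounded by a multiple of the nearest-neighbour exchange form. By local irreducibility, that is bounded by $C\langle G,-LG\rangle$. The energy identity gives (A4) with the $L^2$ norm.

### Poisson–Kirchhoff grids

One time step $Q$ maps $h$ to $h'$ as follows. Split each increment $h(j)-h(j-1)$ as $Y_j+X_j$, according to the conditional law given the sum. Then set
$$h'(j)=h(j-1)+Y_j=h(j)-X_j .$$
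In equilibrium, the interlaced path $\dots,h(j-1),h'(j),h(j),h'(j+1),\dots$ has independent increments. Let $E_j$ resample $h'(j)$ given its two neighbours in this path, and let $F_j$ resample $h(j)$. These operators are orthogonal projections. The forward step is $Q=\prod E_j$, and the reverse step is $\prod F_j$.

Efron's theorem [Ef] states that two independent log-concave variables, conditioned on their sum, are each stochastically increasing in that sum. Therefore every $E_j$ and $F_j$ preserves the order of heights.

Centre the step and take $L=Q-1$, before the remaining normalisations. Increments of $\Phi-\mathbb E\Phi$ over distance $n$ are $O(\sqrt n)$ in every $L^p$. So replacing discrete time by this Poisson clock changes heights by $O(N^{3/8})$.

On functions of $h$, put $R_j=E_jE_{j+1}F_j$. This is a nonnegative self-adjoint Markov operator that preserves order and changes only $h(j)$. The two weight laws have nondegenerate interval supports, so $R_j$ is irreducible given $h(j-1),h(j+1)$. Hence $R_j^n$ converges strongly to the conditional expectation $\Pi_j$ given all heights other than $h(j)$. By exchangeability,
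$$\Pi_jh(j)=\tfrac12\big(h(j-1)+h(j+1)\big).$$

The error $e_n=(R_j^n-\Pi_j)h(j)$ tends to zero in every $L^p$ and satisfies $\|e_n\|_p\le Cp$. Choose $n(k)$ with $\|e_{n(k)}\|_k\le1/k$, and put
$$S_k=\sum_j\big(R_j^{n(k)}-1\big).$$
Then $\kappa e_{n(k)}$ is tame uniformly for $\kappa\in[k,2k]$. It has mean zero given the sum of its two increments. So we can include it in $w$ without changing the three moments. This gives (A1)–(A3).

For (A4) we use the argument of the detectability lemma [AAV]. Let $f$ be a function of $h'$, and put $f_j=\prod_{i<j}E_if$. The projection $F_j$ fixes $f$ and commutes with every $E_i$ except $E_j,E_{j+1}$. Hence
$$\|(1-F_j)Qf\|\le\|(1-F_j)f_{j+2}\|\le\|f_{j+2}-f_j\|.$$
The differences $f_{j+1}-f_j$ are orthogonal. Also $1-R_j^n\le n(1-R_j)$, and $\langle g,(1-R_j)g\rangle=\|(1-F_j)g\|^2$ for functions $g$ of $h$. Therefore
$$\mathcal D_k(Qf)\le2n(k)\big(\|f\|^2-\|Qf\|^2\big).$$
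Summing gives $\sum_{m\ge0}\mathcal D_k(Q^mG)\le\mathcal D_k(G)+2n(k)\|G\|^2$. Since $e^{t(Q-1)}$ is a Poisson mixture of the $Q^m$, convexity gives (A4) with the second norm.

### Proof of Theorem 1 and Corollary 2

By Theorem 13, all the normalised models with $\lambda\ne0$ have the same limit. TASEP at density $1/2$ is one of them, with $\lambda\sqrt\chi=1$.

By [MQR], the rescaled TASEP height function converges to the KPZ fixed point when its initial data converge and satisfy a linear upper bound. In the present normalisation, its limit is $\mathfrak h(t/2,x/2)$. This identifies the transition law of our Markov limit. Undoing the normalisation proves Theorem 1.

For the grid, the speed is minus the mean vertical weight, and $\chi=\sigma_V^2+\sigma_H^2$. Differentiating in the tilt gives
$$\mathsf s'=-\sigma_V^2/\chi,\qquad\mathsf s''=\Delta/\chi^3.$$
The face $(\sigma_H^2N,\sigma_V^2N)$ lies on the characteristic at time $T=\chi N$. The variable $\mathfrak h(1,0)$ has the Baik–Rains law [FS, MQR], and the scale factor is $(\lambda\chi^2T/2)^{1/3}=(\Delta N/2)^{1/3}$.

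The grid itself preserves order, so the proof of Lemma 5(i) applies with $\kappa=0$. Taking $b$ of order $N^{2/3}$ bounds all moments on the scale $N^{1/3}$. This proves Corollary 2. ∎
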